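\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\reals}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Z}{\mathcal Z}
\newcommand{\A}{\mathcal A}
\newcommand{\cN}{\mathcal N}

\title{Noisy Unions of Subspaces in Polynomial Time:\\ Learning without Separation and Clustering at the Optimal Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Gaussian data on a union of unknown linear subspaces, observed in additive Gaussian noise. The subspaces may have any dimensions, and they may intersect, be nested, or nearly coincide. For every noise level that is bounded away from zero, we show that the distribution of the data can be learned in total variation with no separation condition. The running time is polynomial in the ambient dimension, the inverse accuracy, and the inverse of the smallest cluster weight. In particular, for balanced clusters it is polynomial in the number of subspaces. The same method recovers the subspaces, and attains the error of the Bayes classifier that knows them, under a separation condition that is optimal up to a constant factor. The main tool is a pair of couplings, each generated from a single data point, that together allow moments of logarithmic order to be compressed to polynomial size.
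\end{abstract}

\section{Introduction}

Let $P_1,\dots,P_L$ be the orthogonal projections onto $L$ linear subspaces of $\reals^m$. We observe independent data points
\begin{equation}
x=P_l\,a+\sigma e,\qquad a,e\sim\cN(0,I),
\label{eq:model}
\end{equation}
where the label $l$ is drawn with probability $w_l\ge w$, and $l,a,e$ are independent. The labels, the weights, the number $L$, and the subspaces are hidden. Up to scaling, this is the semi-random model of subspace clustering with Gaussian coefficients. We ask for which arrangements of subspaces, and at which noise levels, the problem can be solved in polynomial time.

Guarantees for subspace clustering are usually stated in terms of the affinity. For subspaces of equal dimension $d$, it is determined by $\|P_k-P_l\|_F^2=2d(1-\aff^2)$. Heckel and B\"olcskei \cite{HB13} showed that thresholding based subspace clustering (TSC) succeeds on $N$ noiseless points if all affinities are at most $1/(13\log N)$. Sparse subspace clustering \cite{EV13} has a comparable guarantee \cite{SC12}, and both methods tolerate noise under conditions of the same kind \cite{HB15,SEC14,WX13}. Soltanolkotabi, Elhamifar, and Cand\`es \cite{SEC14} asked for the largest noise level that any algorithm, tractable or not, can handle. Algebraic methods dispense with small affinities, but they either have an exponent that grows with $L$ \cite{VMS05} or need non-degeneracy assumptions \cite{CGKMS24}. Algorithms for general Gaussian mixtures \cite{BDJKKV22} and for centered ones \cite{ABBKS24} are not polynomial in $L$, and for general mixtures there is a statistical query lower bound \cite{DKS17}.

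The closest work concerns mixtures in which each component is described by one vector. Liu and Li \cite{LL22} and Diakonikolas and Kane \cite{DK25} estimate moments of order $\log L$ implicitly, by raising the order in steps and compressing after each step. This has led to polynomial-time learning, without separation, of Gaussian location mixtures \cite{DD26} and of mixtures of linear regressions \cite{CQW26}. The compression relies on the moments being $\sum_l w_l v_l^{\otimes 2j}$, which is a positive semidefinite (PSD) matrix of rank at most $L$. For subspaces, the moments only provide the polynomials $\sum_l w_l(z^TP_lz)^j$. After centering, their flattenings can be indefinite and of superpolynomial rank, so this compression is not available.

{\bf Contributions:}
We give an algorithm, called coupling based subspace clustering (CSC), with the following properties. For $\sigma$ bounded away from zero, it learns the distribution \eqref{eq:model} to accuracy $\varepsilon$ in time polynomial in $m$, $1/w$, and $1/\varepsilon$, for \emph{every} arrangement of subspaces. For every $\sigma\ge0$, it recovers the subspaces in polynomial time if their pairwise Frobenius distances are at least $C(1+\sigma^2)\sqrt{\log(1/w)}$. For balanced clusters and $\sigma$ bounded away from zero, this condition is optimal up to the constant, which answers the question of \cite{SEC14} in that regime. We know of no earlier algorithm that is polynomial in $L$ and achieves either guarantee.

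The new ingredient is the compression step, Lemma~\ref{lem:compress}. From one data point with label $l$, and without knowing $l$, one can generate a pair of points with cross-covariance $I-P_l$. One can also generate a pair with cross-covariance $P_l$ plus a known PSD matrix. Each pair yields a PSD form that dominates the form we would like to compute. Neither form has small rank. We show, however, that every large family of test functions splits into two parts such that one form has small trace on the first part and the other form has small trace on the second.

Several other ingredients are borrowed. The degree-by-degree recursion is that of \cite{LL22,DK25}. Splitting a point by adding and subtracting noise is standard \cite{LDWR23}. Covers by cells and conformal summation are used for location mixtures in \cite{DD26}. Fitting a density by a PSD quadratic form appears in \cite{RC21,PSD26}, and iterative refinement at logarithmic separation appears in \cite{RV17}.

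The results have limits. The exponent for learning without separation grows as $\sigma\to0$. We do not know how to remove this dependence, which was done for regressions in \cite{CQW26}. Also, our polynomials are large, so CSC is not a practical substitute for TSC.

{\bf Notation:}
We write $\|\cdot\|_F$ and $\|\cdot\|$ for the Frobenius and spectral norms, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_p$ for the $L^p$ norm. For a projection $P$ and $t>0$, $\gamma_{P,t}$ denotes the law and the density of $\cN(0,P+tI)$, and $f_t=\sum_lw_l\gamma_{P_l,t}$. For $t\ge\sigma^2$ we can sample from $f_t$ by adding noise to the data. We set
\[
\dist_t(P,Q)=\|P-Q\|_F/t,\qquad \Lambda=\log(1/w),\qquad H=\log\frac{m}{w\varepsilon}.
\]
The \emph{rounding} of a symmetric matrix is the projection onto its eigenvectors with eigenvalue above $1/2$. The letters $C,c$ denote positive constants that may change from line to line. They are absolute unless stated otherwise.

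\section{The CSC algorithm}

CSC first adds so much noise that all subspaces look alike, and then removes the added noise in stages. Set $t_*=100(1+\sigma^2)$ and $R=C_0\sqrt\Lambda$. The algorithm maintains the following object.

\begin{definition}
A set $\Z$ of projections, called centers, is a $t$-cover if $|\Z|\le L$ and every $P_l$ satisfies $\dist_t(P_l,Q)\le R$ for some $Q\in\Z$.
\end{definition}

{\bf Step 1:} Let $t$ be the smallest of $t_*,2t_*,4t_*,\dots$ that is at least $\sqrt m$, and let $\Z=\{0\}$. This is a $t$-cover.

{\bf Step 2:} If $t=t_*$, go to Step 4. Otherwise, for each $Q\in\Z$, compute a space of polynomials that approximately contains the likelihood ratios $\gamma_{P_l,t}/\gamma_{Q,t}$ of all $P_l$ near $Q$ (Appendices~\ref{app:compress} and \ref{app:ratios}).

{\bf Step 3:} By least squares in these spaces, estimate the conditional covariance of the added noise at fresh points. Rescale and round these matrices, and prune the resulting projections to a $(t/2)$-cover (Appendix~\ref{app:cover}). Halve $t$ and return to Step 2.

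{\bf Step 4:} To estimate the density, compute spaces for the square roots of the likelihood ratios at noise level $\sigma^2$, and fit a PSD model on them (Appendix~\ref{app:density}). To cluster, run expectation maximization (EM) with rounding, starting from $\Z$ (Appendix~\ref{app:em}).

{\bf Assumptions for performance analysis:}
The algorithm is given $\sigma$ and $w,\varepsilon\in(0,1/2]$. We count operations on real numbers, including Gaussian sampling, elementary functions, and symmetric eigendecompositions. Time bounds also bound the number of data points.

{\bf Choice of $R$:}
A single point locates its subspace to within $O(\sqrt\Lambda)$ in $\dist_t$. We take the absolute constant $C_0$ large enough for this error to survive the pruning and the halving of $t$. Working at radius $R$ costs $e^{O(R^2)}$, which is polynomial in $1/w$.

\section{Arbitrary subspaces}

In this section nothing is assumed about the dimensions or the relative position of the subspaces.

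\begin{theorem}
\label{thm:cover}
For every $\sigma\ge0$, Steps 1--3 run in time $(m/(w\varepsilon))^{C}$ and return a $t_*$-cover with probability at least $1-\varepsilon$. That is, they return at most $L$ projections such that every $P_l$ is within Frobenius distance $C(1+\sigma^2)\sqrt{\log(1/w)}$ of one of them.
\end{theorem}

Subspaces closer than this may be hard to tell apart statistically. Their joint distribution can nevertheless be learned to any accuracy, and this is our main result.

\begin{theorem}
\label{thm:density}
For every $\sigma_0>0$ there is $C=C(\sigma_0)$ such that the following holds for all $\sigma\ge\sigma_0$. In time $(m/(w\varepsilon))^{C}$, CSC outputs a function $\hat f\ge0$, which can be evaluated within the same time bound, such that
\[
\int|\hat f-f_{\sigma^2}|\le\varepsilon
\]
with probability at least $1-\varepsilon$.
\end{theorem}

The estimate $\hat f$ is a sum of Gaussian densities multiplied by nonnegative polynomials, and need not itself be of the form \eqref{eq:model}. The exponent in Thm.~\ref{thm:density} does not depend on $L$, on the dimensions of the subspaces, or on how large $\sigma$ is.

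\section{Separated subspaces}

We now turn to the labels. For $\sigma>0$, let $\err^*$ be the error probability of the Bayes classifier $x\mapsto\arg\max_lw_l\gamma_{P_l,\sigma^2}(x)$. No classifier does better, even with knowledge of all parameters.

\begin{theorem}
\label{thm:cluster}
Let $\sigma\ge0$ and suppose that
\begin{equation}
\min_{k\ne l}\|P_k-P_l\|_F\ge C(1+\sigma^2)\sqrt{\log(1/w)}.
\label{eq:sep}
\end{equation}
Then, in time $(m/(w\varepsilon))^C$ and with probability at least $1-\varepsilon$, CSC finds $L$ and estimates that satisfy, up to relabeling,
$\|\hat P_l-P_l\|_F\le\varepsilon(1+\sigma^2)$ and $|\hat w_l-w_l|\le\varepsilon$ for all $l$. If $\sigma\ge\sigma_0$, the plug-in classifier has error at most $\err^*+C(\sigma_0)\,\varepsilon/w$.
\end{theorem}

For equal weights and equal dimensions $d$, condition \eqref{eq:sep} reads
\[
\max_{k\neq l}\aff^2\le 1-C\,\frac{(1+\sigma^2)^2\log L}{d}.
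\]
Thus the affinity may tend to $1$ while the noise level grows. The next result shows in two ways that \eqref{eq:sep} is the right condition.

\begin{theorem}
\label{thm:optimal}
\emph{i.} If $\sigma\ge\sigma_0$ and $\err^*\le w^{C(\sigma_0)}$, then \eqref{eq:sep} holds.

\emph{ii.} If $\sigma>0$, $L\ge16$, the weights are equal, the dimensions are equal, and $\|P_k-P_l\|_F^2\le\sigma^2(1+\sigma^2)\log L$ for all $k,l$, then $\err^*\ge1/2$.
\end{theorem}

Suppose that the Bayes classifier labels a batch of at least $w^{-C(\sigma_0)}$ points without error with probability at least $1/2$. Then part i applies, and CSC, trained on polynomially many unlabeled points, matches that success probability to any inverse polynomial accuracy.

Part ii determines the tolerable noise. Consider equal weights and dimensions, with all pairwise values of $1-\aff^2$ of the same order and $d(1-\aff^2)\ge C\log L$. The largest noise variance that permits clustering is then of order $\sqrt{d(1-\aff^2)/\log L}$, and this order is attained in polynomial time.

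\appendix

\section{Preliminaries}

Polynomial time means time $e^{O(H)}$. Every random step below fails with at most a prescribed inverse polynomial probability, at the cost of a larger exponent. For empirical averages this follows from Chebyshev's inequality. Each step uses fresh randomness, and we leave the union bound implicit.

{\bf (F1) Likelihood ratios.} Let $\psi$ be the density ratio of $\cN(0,\Sigma)$ to $\cN(0,\Sigma_0)$. Let $\lambda_i$ be the eigenvalues of $D=\Sigma_0^{-1/2}(\Sigma-\Sigma_0)\Sigma_0^{-1/2}$. Under $\cN(0,\Sigma_0)$,
\begin{equation}
\E\psi^a=\prod_i(1+\lambda_i)^{(1-a)/2}\bigl(1+(1-a)\lambda_i\bigr)^{-1/2}
\label{eq:moment}
\end{equation}
whenever all bases are positive. The logarithm of the $i$th factor is $a(a-1)\lambda_i^2/4+O(|\lambda_i|^3)$. If $\|D\|\le1/10$, it follows that $\E\psi^a\le e^{C\|D\|_F^2}$ for $-1\le a\le4$, and that $\E\psi^{1/2}\le e^{-c\|D\|_F^2}$. For $\gamma_{P,t}/\gamma_{Q,t}$ with $t\ge100$ we have $\|D\|\le1/t$ and $\dist_t(P,Q)/2\le\|D\|_F\le\dist_t(P,Q)$. For all $t>0$,
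\begin{equation}
(P+tI)^{-1}=\frac It-\frac{P}{t(1+t)},\qquad
\log\frac{\gamma_{P,t}(x)}{\gamma_{Q,t}(x)}=\frac{x^T(P-Q)x}{2t(1+t)}+\text{const}.
\label{eq:inverse}
\end{equation}

{\bf (F2) Quadratic forms.} Let $z\sim\cN(0,I)$, let $A$ be symmetric, and put $Y=z^TAz-\tr A$. Then $\|Y\|_p\le C(\sqrt p\,\|A\|_F+p\|A\|)$ for $p\ge2$. If $\|A\|\le1/4$, then $\E e^{Y}\le e^{C\|A\|_F^2}$.

{\bf (F3) Hypercontractivity} \cite{J97}{\bf.} A real or complex polynomial $p$ of degree $k$ in Gaussian variables satisfies $\|p\|_a\le(a-1)^{k/2}\|p\|_2$ for $a\ge2$.

{\bf (F4) Orthonormalization.} Suppose that we can evaluate $N$ polynomials of degree at most $k$. Then we can find a basis of their span whose Gaussian Gram matrix is within $\eta$ of $I$ in spectral norm, using $\mathrm{poly}(N,2^k,1/\eta)$ evaluations. Indeed, in a true orthonormal basis the empirical Gram matrix is close to $I$, by (F3) and Chebyshev's inequality. So it suffices to orthonormalize with respect to the empirical inner product.

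{\bf (F5) Rounding.} Let $P$ be a projection and $S=P+S_1+S_2$, with $S_1$ symmetric and $S_2\succeq0$. The rounding $\hat P$ of $S$ satisfies
\[
\|\hat P-P\|_F\le2\|S_1\|_F+\sqrt{2\tr S_2}.
\]
To see this, note that $\langle\hat P-P,S-I/2\rangle\ge0$ and $\langle P-\hat P,P-I/2\rangle=\|\hat P-P\|_F^2/2$. Adding these and using $\|\hat P-P\|\le1$ gives $\|\hat P-P\|_F^2/2\le\|\hat P-P\|_F\|S_1\|_F+\tr S_2$.

\medskip
In the rest of this appendix and in Appendices~\ref{app:compress} and \ref{app:ratios}, fix $t\ge t_*$, a known $t$-cover $\Z$, and a center $P_0\in\Z$. Write
\[
\gamma=\gamma_{P_0,t},\qquad\gamma_l=\gamma_{P_l,t},\qquad\psi_l=\gamma_l/\gamma,\qquad\rho_l=\dist_t(P_l,P_0).
\]
For $b\ge0$ define the cell $\A_b=\{x:\max_{Q\in\Z}\gamma_{Q,t}(x)\le e^b\gamma(x)\}$.

\begin{lemma}
\label{lem:cell}
We have $\gamma(\A_b^c)\le e^{-b}/w$. For every $l$,
\[
\gamma_l(\A_b)\le\|\psi_l1_{\A_b}\|_{L^2(\gamma)}\le\exp\bigl(C(b+R^2)-c\rho_l^2\bigr).
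\]
\end{lemma}

\begin{proof}
The first claim follows from Markov's inequality and $|\Z|\le1/w$. For the second, let $Q\in\Z$ be within $R$ of $P_l$ and write $\gamma_Q=\gamma_{Q,t}$. By Cauchy--Schwarz and (F1),
\[
\int_{\A_b}\frac{\gamma_l^2}{\gamma}\le e^b\int_{\A_b}\frac{\gamma_l^2}{\gamma_Q}\le e^{b+CR^2}\gamma_Q(\A_b)^{1/2},
\qquad
\gamma_Q(\A_b)\le e^{b/2}\int\sqrt{\gamma_Q\gamma}\le e^{b/2-c\,\dist_t(Q,P_0)^2}.
\]
Finally, $\dist_t(Q,P_0)^2\ge\rho_l^2/2-R^2$.
\end{proof}

\section{Compression}
\label{app:compress}

Given $N$ features, we find a much smaller subspace of $\reals^N$ that nearly contains their mean under each nearby component.

\begin{lemma}
\label{lem:compress}
Let $h\ge\max(H,R^2)$. There is $N_0=e^{O(h)}$ with the following property. Let $N\ge N_0$, and let $\phi=\phi(x,\omega)\in\reals^N$ be a function of $x$ and of independent auxiliary randomness $\omega$, with $\E_{\gamma}\phi\phi^T\preceq I$. Using $\mathrm{poly}(N)$ operations and evaluations of $\phi$, we can compute a subspace $E\subset\reals^N$ with $\dim E\le N/m^2$ such that $\E_{\gamma_l}\phi$ is within $e^{-h}$ of $E$ whenever $\rho_l^2\le h$.
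\end{lemma}

\begin{proof}
Put $\tau=e^{-h}$.

\emph{Truncation.} Let $B=e^b$, and let $\phi_0=\phi\cdot1\{x\in\A_b,\ |\phi|^2\le NB\}$. Under $\gamma$, the discarded event has probability at most $2e^{-b}/w$. If $\rho_l^2\le h$ and $a$ is a unit vector, H\"older's inequality and (F1) give
\[
|a^T\E_{\gamma_l}(\phi-\phi_0)|\le\|a^T\phi\|_2\,\|\psi_l\|_4\,(2e^{-b}/w)^{1/4}\le e^{Ch-b/4}.
\]
Fix $b$ to be a multiple of $h$ for which this is at most $\tau/2$. It remains to approximate $\nu_l=\E_{\gamma_l}\phi_0$ to within $\tau/2$.

\emph{Splitting the features.} Let $u=P_0x$ and $G=\E_\gamma[\phi_0\phi_0^T\mid u]$. Given $u$, let $\hat G$ be the average of $N$ independent copies of $\phi_0\phi_0^T$. Each copy is obtained by redrawing $\omega$ and redrawing $(I-P_0)x$ from its law under $\gamma$. Let $\Pi$ be the projection onto the eigenvectors of $\hat G$ with eigenvalue above $N^{2/3}$. Thus $\Pi$ is a function of $u$ and of independent randomness $\xi$. Set
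\[
\phi_1=(I-\Pi)\phi_0,\qquad\phi_2=\Pi\phi_0,\qquad\nu_{l,i}=\E_{\gamma_l}\phi_i .
\]
Then $\nu_l=\nu_{l,1}+\nu_{l,2}$.

\emph{Two couplings.} From a data point $x_0$, form pairs $(x,x')$ as follows, with all added Gaussians independent:
\begin{align*}
\text{pair 1:}\quad&y=x_0+\cN\bigl(0,(\tfrac t2-\sigma^2)I+\tfrac t2P_0\bigr),&&g\sim\cN\bigl(0,\tfrac t2(I-P_0)\bigr),&&(x,x')=(y+g,\,y-g);\\
\text{pair 2:}\quad&y=x_0+\cN\bigl(0,(\tfrac{t-1}2-\sigma^2)I\bigr),&&g\sim\cN\bigl(0,\tfrac{t+1}2I\bigr),&&(x,x')=(g+y,\,g-y).
\end{align*}
Given the label $l$, both $x$ and $x'$ have law $\gamma_l$ in either pair. Their cross-covariance is $P_l+tP_0$ in pair 1 and $I-P_l$ in pair 2. In pair 1 we also have $P_0x=P_0x'$.

Let $M_i=\E\,\phi_i(x)\phi_i(x')^T$, with the expectation over pair $i$. The two factors use independent copies of $\omega$. They share $\xi$ in pair 1, and hence share $\Pi$. They use independent copies of $\xi$ in pair 2.

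Both cross-covariances lie between $0$ and $P_l+tI$ in the PSD order. So, given $l$, the points $x,x'$ are conditionally i.i.d.\ given a latent Gaussian vector with that covariance. Conditioning on this vector (and on $\xi$ in pair 1) and applying Jensen's inequality, we get $M_i\succeq\sum_lw_l\nu_{l,i}\nu_{l,i}^T$. Hence, for every $l$,
\begin{equation}
M:=2(M_1+M_2)\succeq w\,\nu_l\nu_l^T .
\label{eq:dominate}
\end{equation}

\emph{The trace of $M$.} Let $Y_i=\phi_i(x)^T\phi_i(x')/N$ for pair $i$. Then $|Y_i|\le B$, and $Y_i=0$ unless $x\in\A_b$. Write $\E_l$ for the expectation given label $l$, and $\E_0$ for the expectation when $x_0\sim\cN(0,P_0+\sigma^2I)$.

Under $\E_0$, the points of pair 1 are independent given $u$. Therefore
\[
N^2\E_0Y_1^2=\E\|(I-\Pi)G(I-\Pi)\|_F^2
\le2\E\|G-\hat G\|_F^2+2\E\|(I-\Pi)\hat G(I-\Pi)\|_F^2
\le2NB^2+2N^{5/3}B .
\]
The last step uses that $(I-\Pi)\hat G(I-\Pi)$ has spectral norm at most $N^{2/3}$ and trace at most $NB$.

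Under $\E_0$, the vectors $P_0x$ and $P_0x'$ of pair 2 are independent, because $P_0(I-P_0)P_0=0$. So the two projections $\Pi,\Pi'$ are independent. Moreover $\E\Pi\preceq N^{-2/3}\E\hat G\preceq N^{-2/3}I$. Therefore
\[
\E_0Y_2^2\le B^2\,\E\|\Pi\Pi'\|_F^2=B^2\tr\bigl((\E\Pi)^2\bigr)\le B^2N^{-1/3}.
\]
In both cases $\E_0Y_i^2\le4B^2N^{-1/3}$.

The label enters only through $y$, whose covariance is at least $\frac{t-1}2I$. Applying Cauchy--Schwarz and (F1) to the law of $y$ gives $\E_l|Y_i|\le2Be^{C\rho_l^2}N^{-1/6}$. We use this bound when $\rho_l^2\le h'$. When $\rho_l^2>h'$, we use $\E_l|Y_i|\le B\gamma_l(\A_b)$ and Lemma~\ref{lem:cell}. Together these give
\[
\tr M\le4N\bigl(2Be^{Ch'}N^{-1/6}+Be^{C(b+h)-ch'}\bigr).
\]
First take $h'$ to be a large multiple of $h$, and then take $N_0=e^{O(h)}$ large enough. We obtain
\begin{equation}
\tr M\le\frac{w\tau^2}{16m^2}\,N .
\label{eq:trace}
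\end{equation}

\emph{The subspace.} The entries of $M$ are means of observable variables bounded by $4NB$. So we can compute a symmetric $\hat M$ with $\|\hat M-M\|\le w\tau^2/16$. Let $E$ be spanned by the eigenvectors of $\hat M$ with eigenvalue above $w\tau^2/8$. Since $M\succeq0$, \eqref{eq:trace} gives $\dim E\le N/m^2$. Every unit vector $a\perp E$ has $a^TMa\le w\tau^2/4$, and so $|a^T\nu_l|\le\tau/2$ by \eqref{eq:dominate}.
\end{proof}

\section{Spaces of likelihood ratios}
\label{app:ratios}

Let $\zeta$ be a standard complex Gaussian vector in $\mathbb C^m$, so that $\E|\zeta_a|^2=1$. On polynomials with real coefficients we use the inner product $\langle p,q\rangle=\E\,p(\zeta)\overline{q(\zeta)}$. Monomials are orthogonal, and $\langle(a^T\zeta)^k,p\rangle=k!\,p(a)$ for real $a$ and $p$ homogeneous of degree $k$. Put $\Sigma_0=P_0+tI$ and $D_l=\Sigma_0^{-1/2}(P_l-P_0)\Sigma_0^{-1/2}$.

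\begin{lemma}
\label{lem:powers}
Let $\beta\ge1$ be a constant, let $J\ge\max(H,R^2)$ be an integer, and let $q_l(\zeta)=\zeta^TD_l\zeta/(2J)$. In time $e^{O(J)}$ we can compute spaces $V_0,\dots,V_J$ with the following properties. The space $V_j$ consists of real homogeneous polynomials of degree $2j$ and has dimension $e^{O(J)}$. If $\rho_l^2\le J$, then $\|q_l^j\|_2\le C^j$, and $q_l^j$ is within $e^{-\beta J}$ of $V_j$. Only the constants in $O(J)$ depend on $\beta$.
\end{lemma}

\begin{proof}
Let $\rho_l^2\le J$. The real and imaginary parts of $q_l$ are centered Gaussian quadratic forms, so $\|q_l\|_{2J+2}\le C$ by (F2). For $p$ of degree at most $2J$, H\"older's inequality and (F3) give
\begin{equation}
\|q_lp\|_2\le\|q_l\|_{2J+2}\|p\|_{2+2/J}\le C(1+2/J)^J\|p\|_2\le C\|p\|_2 .
\label{eq:mult}
\end{equation}
In particular, $\|q_l^j\|_2\le C^j$.

Let $h$ be a large multiple of $J$, and let $N_0$ be given by Lemma~\ref{lem:compress}. Let $V_0$ consist of the constants. Suppose that $\dim V_{j-1}\le N_0$, and that all relevant $q_l^{j-1}$ are within $\delta_{j-1}$ of $V_{j-1}$. Let $W$ be the span of the products of $V_{j-1}$ with the monomials $\zeta_a\zeta_b$. By \eqref{eq:mult}, $q_l^j$ is within $C\delta_{j-1}$ of $W$. By (F4), find a basis $p_1,\dots,p_N$ of $W$ whose Gram matrix $\Gamma$ satisfies $\|\Gamma-I\|\le e^{-h}$. Note that $N\le m^2N_0$. If $N\le N_0$, set $V_j=W$.

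Otherwise, apply Lemma~\ref{lem:compress} to the features
\[
\phi_a(x,\omega)=2^{-j-1}\operatorname{Re}p_a(\Sigma_0^{-1/2}x+i\omega),\qquad\omega\sim\cN(0,I).
\]
Under $\gamma$ the argument of $p_a$ has the law of $\sqrt2\,\zeta$, so $\E_\gamma\phi\phi^T\preceq I$. Under $\gamma_l$ we have $z=\Sigma_0^{-1/2}x\sim\cN(0,I+D_l)$, and
\[
\E\,p(z+i\omega)=\frac{J^j}{j!}\langle p,q_l^j\rangle
\]
for every real homogeneous $p$ of degree $2j$. Indeed, both sides equal $(2j-1)!!\,(a^TD_la)^j$ for $p=(a^T\zeta)^{2j}$, and such powers span the space. Since $J^j\ge j!$, the vector $c_l=(\langle p_a,q_l^j\rangle)_a$ is within $2^{j+1}e^{-h}$ of the resulting subspace $E$.

Set $V_j=\{\sum_ae_ap_a:e\in E\}$. Its dimension is at most $N/m^2\le N_0$. The projection of $q_l^j$ onto $W$ has coefficient vector $\Gamma^{-1}c_l$, which is within $C^je^{-h}$ of $c_l$. So we may take $\delta_j=C\delta_{j-1}+C^je^{-h}$. It follows that $\delta_j\le C^Je^{-h}\le e^{-\beta J}$.

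Each basis is stored as a list of linear combinations of products of the previous basis with monomials. Evaluating all bases at a point therefore takes time $e^{O(J)}$.
\end{proof}

The next lemma passes from these powers to likelihood ratios, possibly at a lower noise level.

\begin{lemma}
\label{lem:ratios}
Let $K\ge1$, $t/K\le s\le t$, and $h\ge\max(H,R^2)$. Let $\theta=1/2$; if $s=t$, we also allow $\theta=1$. In time $e^{O(h)}$ we can compute a space $U$ of real polynomials, of degree $O(h)$ and dimension $e^{O(h)}$, such that $(\gamma_{P_l,s}/\gamma_{P_0,s})^\theta$ is within $e^{-h}$ of $U$ in $L^2(\gamma_{P_0,s})$ whenever $\rho_l^2\le h$. All constants here and in the proof depend only on $K$.
\end{lemma}

\begin{proof}
Fix such an $l$, let $X=\theta\log(\gamma_{P_l,s}/\gamma_{P_0,s})$, and put $b=1/(2K)$. We first claim that, under $\gamma_{P_0,s}$,
\begin{equation}
\E e^{aX}\le e^{Ch}\qquad\text{for }-2b\le a\le2+2b .
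\label{eq:mgf}
\end{equation}
For $\theta=1$ this is (F1). For $\theta=1/2$, use \eqref{eq:moment} with exponent in $[-b,1+b]$. Since $s\ge1/K$, the eigenvalues lie in $[-K/(K+1),K]$, and so all bases are at least $1/(2K+2)$. Each factor is therefore at most $e^{C\lambda_i^2}$, and $\sum_i\lambda_i^2\le K^2h$.

\emph{Approximation by a polynomial in $X$.} By \eqref{eq:mgf}, the map $z\mapsto e^{zX}\in L^2$ is analytic and bounded by $e^{Ch}$ on the strip $-b<\operatorname{Re}z<1+b$. Let $\chi$ be the conformal map from the unit disc onto this strip with $\chi(0)=0$ and $\chi'(0)>0$. By symmetry, $\chi$ has real Taylor coefficients and $z_1=\chi^{-1}(1)\in(0,1)$. By Cauchy's estimate, the Taylor coefficients of $z\mapsto e^{\chi(z)X}$ have norm at most $e^{Ch}$. Truncating this series at order $J$ and evaluating at $z_1$ gives
\[
\Bigl\|e^X-\sum_{j\le J}c_j\frac{X^j}{j!}\Bigr\|_2\le\frac{e^{Ch}z_1^J}{1-z_1},
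\qquad c_j=\sum_{k\le J}z_1^k\,[z^k]\chi(z)^j .
\]
Cauchy's estimate on $|z|=1/2$ shows that $|c_j|\le C^J$. Fix an integer $J\ge h$, with $J=O(h)$, for which the error is at most $e^{-h}/2$.

\emph{Approximation of the powers of $X$.} Let $x,g$ be independent with law $\gamma_{P_0,s}$, and put
\[
\zeta'=\frac{\Sigma_0^{1/2}(x+ig)}{\sqrt2\,(1+t)} .
\]
Then $\zeta'$ has the law of $A\zeta$ for a symmetric $A$ with $\|A\|\le1$. Expanding in monomials in an eigenbasis of $A$ shows that $\|p(\zeta')\|_2\le\|p(\zeta)\|_2$ for all polynomials $p$. By \eqref{eq:inverse},
\[
X(x)=X(g)+\kappa J\bigl(q_l(\zeta')+\overline{q_l(\zeta')}\bigr),\qquad\kappa=\frac{\theta(1+t)^2}{s(1+s)}\le4K^2 .
\]
Consequently,
\[
\frac{X(x)^j}{j!}=\sum_{j_0+j_1+j_2=j}\frac{X(g)^{j_0}}{j_0!}\,\frac{(\kappa J)^{j_1+j_2}}{j_1!\,j_2!}\;q_l(\zeta')^{j_1}\,\overline{q_l(\zeta')^{j_2}} .
\]
Replace each $q_l^k$ by its best approximation in the space $V_k$ of Lemma~\ref{lem:powers}. The sum stays real, by the symmetry between $j_1$ and $j_2$. To bound the change, apply H\"older's inequality with three $L^6$ norms. We have $\|X(g)^{k}/k!\|_6\le C^J$ by \eqref{eq:mgf}, and $(\kappa J)^k/k!\le e^{\kappa J}$. By (F3), $\|q_l^k(\zeta')\|_6\le C^J$, and the approximation errors have $L^6$ norm at most $5^Je^{-\beta J}$. So $\sum_jc_jX(x)^j/j!$ changes by at most $C^Je^{-\beta J}$ in $L^2$, jointly in $x$ and $g$.

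Take $\beta$ large and draw a single $g$. By Markov's inequality, with high probability the change is at most $e^{-h}/2$ in $L^2(\gamma_{P_0,s})$ for all relevant $l$. For this fixed $g$, the numbers $X(g)$ are constants. We can therefore let $U$ be the span of the functions $x\mapsto\operatorname{Re}\bigl(p(\zeta')\overline{p'(\zeta')}\bigr)$, where $p,p'$ run through the bases of $V_0,\dots,V_J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cover}}
\label{app:cover}

Step 1 yields a cover because $\|P_l\|_F\le\sqrt m$. There are $O(\log m)$ rounds, each with $2t_*\le t\le2\sqrt m$. It suffices to turn a $t$-cover $\Z$ into a $(t/2)$-cover in polynomial time.

Write $x=x_0+\sqrt v\,g$, where $x_0$ is a data point, $v=t-\sigma^2\geq t/2$, and $g\sim\cN(0,I)$. Let $\pi_k(x)=w_k\gamma_k(x)/f_t(x)$ be the posterior probabilities, and let $\Sigma_k=P_k+tI$. Given $x$ and the label $k$, we have $g\sim\cN(\sqrt v\,\Sigma_k^{-1}x,\ I-v\Sigma_k^{-1})$. Hence, by \eqref{eq:inverse},
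\begin{equation}
S(x):=\frac{t(1+t)}{v}\Bigl(\operatorname{Cov}(g\mid x)-\frac{\sigma^2}{t}I\Bigr)=\sum_k\pi_k(x)P_k+\frac{\operatorname{Cov}_{k\sim\pi(x)}(P_kx)}{t(1+t)} .
\label{eq:S}
\end{equation}

\emph{Estimating $S$.} The ball $|x|^2\le100m(1+t)/w$ has $f_t$-mass at least $1-w/100$. Partition it according to the center that maximizes $\gamma_{Q,t}(x)$. Let $\A\subset\A_0$ be the part belonging to a center $P_0$, and use the notation of Lemma~\ref{lem:cell}. For $Y\in\{1,g_a,g_ag_b\}$ put
\[
F_Y(x)=\E[Y\mid x]\,\frac{f_t(x)}{\gamma(x)}=\sum_lw_l\,\psi_l(x)\,\E[Y\mid x,l].
\]
Each $\E[Y\mid x,l]$ is a polynomial of degree at most $2$, bounded by $e^{O(H)}$ on the ball.

Let $\delta$ be any inverse polynomial, and let $h$ be a sufficiently large multiple of $H$. Take $U$ from Lemma~\ref{lem:ratios} with $s=t$ and $\theta=1$. Let $U'$ be the span of the products of $U$ with polynomials of degree at most $2$. The terms of $F_Y$ with $\rho_l^2>h$ are negligible on $\A$ by Lemma~\ref{lem:cell}, and the others are approximated by Lemma~\ref{lem:ratios}. Thus some $p\in U'$ has $\|(p-F_Y)1_\A\|_{L^2(\gamma)}\le\delta/2$. By (F1) and (F3), this $p$ has norm $e^{O(h)}$ in $L^2(\gamma)$.

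Up to an additive constant, $\|(p-F_Y)1_\A\|_{L^2(\gamma)}^2$ equals
\[
\E_\gamma[1_\A p^2]-2\,\E[1_\A(x)p(x)Y].
\]
In a basis from (F4), the coefficients of this convex quadratic are means of observable variables. Their variances are $e^{O(h)}$, by (F3) and because
$\E_{f_t}[1_\A p^4]\le\|1_\A f_t/\gamma\|_2\|p\|_8^4$, where the first factor is bounded by Lemma~\ref{lem:cell}. Minimizing the empirical quadratic over a ball of radius $e^{O(h)}$ gives $\hat F_Y$ with $\|(\hat F_Y-F_Y)1_\A\|_{L^2(\gamma)}\le\delta$.

Since $F_1=f_t/\gamma$, we have
\[
\E_{f_t}\bigl[1_\A\,|\hat F_Y/F_1-\E[Y\mid x]|\bigr]=\E_\gamma\bigl[1_\A|\hat F_Y-F_Y|\bigr]\le\delta .
\]
This holds in particular for $Y=1$. Apply Markov's inequality and a union bound over $Y$ and the centers. For $\delta$ small enough, the ratios $\hat F_Y/\hat F_1$ give a symmetric estimate $\hat S$ with $\|\hat S(x)-S(x)\|_F\le1$ outside a set of $f_t$-mass $w/50$. Let $\hat P(x)$ be the rounding of $\hat S(x)$, or $0$ where the estimate is undefined.

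\emph{Most candidates are accurate.} Let $x$ have label $l$, and write $\rho_{kl}=\dist_t(P_k,P_l)$. Since $\pi_k\le(\gamma_k/(w\gamma_l))^{1/2}$, (F1) gives $\E_{\gamma_l}\pi_k\le w^{-1/2}e^{-c\rho_{kl}^2}$. For $C$ large, the terms with $\rho_{kl}^2>C\Lambda$ therefore contribute at most $w/100$ to the expectation of $\sum_k\pi_k\rho_{kl}^2$. So, with probability at least $1-w/100$,
\[
\sum_k\pi_k(x)\rho_{kl}^2\le C\Lambda .
\]
By Gaussian concentration and $\|P_k-P_l\|\le1$, with probability at least $1-w/100$ we also have
\[
|(P_k-P_l)x|\le\sqrt{1+t}\,\bigl(t\rho_{kl}+C\sqrt\Lambda\bigr)\quad\text{for all }k.
\]
On these events, the first term of \eqref{eq:S} is within $Ct\sqrt\Lambda$ of $P_l$ in Frobenius norm. The second term is PSD, with trace at most $\sum_k\pi_k|(P_k-P_l)x|^2/(t(1+t))\le Ct\Lambda$. By (F5), outside an event of total probability $w/20$,
\[
\dist_t(\hat P(x),P_l)\le r:=C_1\sqrt\Lambda .
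\]
The absolute constant $C_1\ge1$ does not depend on $C_0$. We fix $C_0=14C_1$.

\emph{Pruning.} Compute candidates $\hat P(x)$ for polynomially many, say $n$, fresh points. With high probability, each $P_l$ has at least $wn/2$ candidates within $\dist_t$-distance $r$. Also, fewer than $wn/4$ candidates are farther than $r$ from all $P_l$.

Keep the candidates that have at least $wn/2$ candidates within distance $2r$. Every candidate within $r$ of some $P_l$ is kept, and every kept candidate is within $3r$ of some $P_l$. Among the kept candidates, take a maximal subset with pairwise distances above $6r$. It has at most $L$ elements, and each $P_l$ is within $7r$ of one of them. In $\dist_{t/2}$ this distance is at most $14r=R$, so the subset is a $(t/2)$-cover. \qed

\section{Proof of Theorem~\ref{thm:density}}
\label{app:density}

In this appendix constants depend on $\sigma_0$. Let $\Z$ be the $t_*$-cover from Thm.~\ref{thm:cover}, let $h$ be a large multiple of $H$, and put $\delta=e^{-h}$ and $f=f_{\sigma^2}$. For each $Q\in\Z$, apply Lemma~\ref{lem:ratios} with $s=\sigma^2$, $\theta=1/2$, and $K=100(1+\sigma_0^{-2})$. By (F4), find a basis $\phi_Q$ of the resulting space whose Gram matrix in $L^2(\gamma_{Q,\sigma^2})$ is within $\delta$ of $I$. Let $N=e^{O(h)}$ be the total number of basis functions. For a block diagonal $A=(A_Q)_{Q\in\Z}\succeq0$ of trace $1$, define
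\[
p_A(x)=\sum_{Q\in\Z}\gamma_{Q,\sigma^2}(x)\,\phi_Q(x)^TA_Q\,\phi_Q(x).
\]
Then $p_A\ge0$ and $|\int p_A-1|\le\delta$.

For each $l$ choose a center $Q$ within $R$ of $P_l$. The function $(\gamma_{P_l,\sigma^2}/\gamma_{Q,\sigma^2})^{1/2}$ has norm $1$ in $L^2(\gamma_{Q,\sigma^2})$. So it is within $C\delta$ of $a_l^T\phi_Q$ for some unit vector $a_l$. Placing $w_la_la_l^T$ in block $Q$ and summing over $l$ gives a matrix $A^*$ with $\int|p_{A^*}-f|\le C\delta$, by Cauchy--Schwarz.

Let $p_0=p_{I/N}$, which is positive almost everywhere and satisfies $p_A\le Np_0$. The function
\[
\mathcal L_A(x)=\log\bigl(\delta+p_A(x)/p_0(x)\bigr)
\]
is concave and $(N/\delta)$-Lipschitz in $A$, and $|\mathcal L_A|\le Ch$. Its empirical mean over data points can thus be maximized to within $\delta$ in polynomial time, for instance by projected gradient ascent. Call the result $\hat A$. By Hoeffding's inequality and a net over $A$, polynomially many points give $\E_f(\mathcal L_{A^*}-\mathcal L_{\hat A})\le3\delta$.

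Put $\tilde p_A=p_A+\delta p_0$. Replacing $f$ by $\tilde p_{A^*}$ changes the last expectation by at most $C\delta h$. Hence
\[
\int\tilde p_{A^*}\log(\tilde p_{A^*}/\tilde p_{\hat A})\le C\delta h .
\]
Both functions have mass $1+O(\delta)$. Normalizing them and applying Pinsker's inequality, we find that $\hat f=p_{\hat A}$ satisfies $\int|\hat f-f|\le C\sqrt{\delta h}\le\varepsilon$. \qed

\section{Proofs of Theorems~\ref{thm:cluster} and \ref{thm:optimal}}
\label{app:em}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Work at $t=t_*$, with $\gamma_l,\pi_l,\Sigma_l,\rho_{kl}$ as in Appendix~\ref{app:cover}. By \eqref{eq:sep}, $\rho_{kl}\ge C_2R$ for $k\neq l$, where the absolute constant $C_2$ is as large as we like. The $t_*$-cover has at most $L$ centers, so it consists of exactly one center $\hat P_l$ within $R$ of each $P_l$. This determines $L$. Start from these centers and from $\hat w_l=1/L$. Measure the error by
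\[
\alpha=\max_l\max\Bigl(\dist_t(\hat P_l,P_l),\ |\log(\hat w_l/w_l)|/\sqrt\Lambda\Bigr).
\]
Initially $\alpha\le R$. Let $\hat\pi_l$ be the posteriors under the current estimates. One iteration replaces $\hat w_l$ by $w_l'=\E_{f_t}\hat\pi_l$, and replaces $\hat P_l$ by the rounding of
\[
S_l=\E_{f_t}[\hat\pi_l\,(xx^T-tI)]/w_l' .
\]
We show that this contracts $\alpha$ whenever $\alpha\le R$.

Let $\xi_j=\log\bigl(\hat w_j\gamma_{\hat P_j,t}/(w_j\gamma_j)\bigr)$. Its mean under $\gamma_j$ is the log-ratio of the weights minus a Kullback--Leibler divergence of size $O(\alpha^2)$. By \eqref{eq:inverse}, passing from $\gamma_j$ to $\gamma_k$ changes the mean by at most $\alpha\rho_{jk}$. Under $\gamma_k$, the centered part of $\xi_j$ is a quadratic form in standard Gaussians with Frobenius norm at most $\alpha$ and spectral norm at most $1/t$. So (F2) gives
\begin{equation}
\|\xi_j\|_{L^4(\gamma_k)}\le C\alpha(R+\rho_{jk}),\qquad\E_{\gamma_k}e^{|\xi_j|}\le e^{CR(R+\rho_{jk})}.
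\label{eq:xi}
\end{equation}

Interpolate between $\pi$ and $\hat\pi$ by $\pi_j^\theta\propto w_j\gamma_je^{\theta\xi_j}$, for $0\le\theta\le1$. Since $\pi_j^\theta\le1$,
\[
(\pi_j^\theta)^8\le\bigl(w^{-1}(\gamma_j/\gamma_k)\,e^{|\xi_j|+|\xi_k|}\bigr)^{1/4}.
\]
By H\"older's inequality, (F1), and \eqref{eq:xi}, the right side has $\gamma_k$-mean at most $\exp(CR(R+\rho_{jk})-c\rho_{jk}^2)$. For $C_2$ large it follows that $\|\pi_j^\theta\|_{L^8(\gamma_k)}\le e^{-c\rho_{jk}^2}$ when $j\neq k$. This bound is trivial when $j=k$.

Now $\partial_\theta\pi_l^\theta=\sum_{j\ne l}\pi_l^\theta\pi_j^\theta(\xi_l-\xi_j)$. H\"older's inequality with exponents $8,8,4$ yields
\[
\|\hat\pi_l-\pi_l\|_{L^2(\gamma_k)}\le C\alpha\sum_{j\ne l}(R+\rho_{lk}+\rho_{jk})\,e^{-c(\rho_{lk}^2+\rho_{jk}^2)} .
\]
In each term, at least one of $\rho_{lk},\rho_{jk}$ is at least $C_2R$. Therefore
\begin{equation}
(1+\rho_{lk})\,\|\hat\pi_l-\pi_l\|_{L^2(\gamma_k)}\le\eta\alpha ,
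\label{eq:post}
\end{equation}
where $\eta$ can be made an arbitrarily high fixed power of $w$ by increasing $C_2$.

It follows that $|w_l'-w_l|\le\eta\alpha\le w/2$. Since $\E_{f_t}[\pi_l(xx^T-\Sigma_l)]=0$, we have
\[
S_l-P_l=\E_{f_t}\bigl[(\hat\pi_l-\pi_l)(xx^T-\Sigma_l)\bigr]/w_l' .
\]
For symmetric $A$ with $\|A\|_F=1$, the variable $\langle A,xx^T-\Sigma_l\rangle$ has $L^2(\gamma_k)$ norm at most $Ct(1+\rho_{lk})$. So \eqref{eq:post} gives $\|S_l-P_l\|_F\le Ct\eta\alpha/w$. By (F5), the new error is at most $C\eta\alpha/w\le\alpha/4$. Replacing the expectations by averages over polynomially many fresh points adds an arbitrarily small inverse polynomial error. After $O(H)$ iterations the estimates are as claimed.

Finally, let $\sigma\ge\sigma_0$. The excess error of the plug-in classifier is at most
$\sum_l\int|w_l\gamma_{P_l,\sigma^2}-\hat w_l\gamma_{\hat P_l,\sigma^2}|$.
By Pinsker's inequality, $\int|\gamma_{P_l,\sigma^2}-\gamma_{\hat P_l,\sigma^2}|\le C(\sigma_0)\|\hat P_l-P_l\|_F/\sigma^2\le C(\sigma_0)\varepsilon$. As $L\le1/w$, the sum is at most $C(\sigma_0)\varepsilon/w$.
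\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
For part i, fix $k\ne l$. By Cauchy--Schwarz and \eqref{eq:moment} with $a=1/2$,
\[
\err^*\ge w\int\min(\gamma_{P_k,\sigma^2},\gamma_{P_l,\sigma^2})
\ge\frac w2\Bigl(\int\sqrt{\gamma_{P_k,\sigma^2}\gamma_{P_l,\sigma^2}}\Bigr)^2
\ge\frac w2\exp\Bigl(-C(\sigma_0)\frac{\|P_k-P_l\|_F^2}{(1+\sigma^2)^2}\Bigr).
\]
If $\err^*$ is at most a sufficiently high power of $w$, this forces \eqref{eq:sep}.

For part ii, \eqref{eq:inverse} shows that the Kullback--Leibler divergence between two components of equal dimension is $\|P_k-P_l\|_F^2/(4\sigma^2(1+\sigma^2))$. This is at most $(\log L)/4$. Fano's inequality gives $\err^*\ge3/4-\log2/\log L\ge1/2$.
\end{proof}

\end{document}
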